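# Fully Dynamic Planar $k$-Nearest Neighbor Queries with Optimal Query Time and Worst-Case Updates

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the $k$ nearest neighbors of a point in the plane can be reported in optimal $O(\log n+k)$ time while every insertion and every deletion takes polylogarithmic time in the worst case. The data structure is deterministic. It also answers extreme point and halfspace range reporting queries on a dynamic three-dimensional point set in optimal time. Earlier structures with polylogarithmic operations had only amortized deletion bounds, and their fastest $k$-nearest neighbor queries took $O(\log^2 n/\log\log n+k)$ time. Our main tool replaces each Voronoi cell by one segment that remains valid under deletions. This lets a single binary search run through all subsets of the logarithmic method. We also maintain the planar diameter and bichromatic closest pair in polylogarithmic worst-case time.

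## 1 Introduction

A $k$-nearest neighbor query on a set of $n$ points in the plane specifies a point $q$ and an integer $k$, and asks for the $k$ points closest to $q$, in any order. For a static set, these queries and the closely related halfspace range reporting queries in $\mathbb R^3$ take $O(\log n+k)$ time [1, 11], which is optimal. We show that the same query time is possible for a fully dynamic set, with polylogarithmic time for each individual update.

**Previous Work.** Table 1 lists the published bounds. An explicit Voronoi diagram is too expensive to maintain, even under insertions alone [3]. The logarithmic method of Bentley and Saxe [5] supports insertions with $O(\log^2 n)$ query time. Iacono and Nekrich [18] reduced this to $O(\log n)$ for $k=1$. Their method allows deletions if each deletion time is known when the point is inserted.

For arbitrary deletions, Agarwal and Matoušek [2] obtained optimal queries with $O(n^\varepsilon)$ update time. Chan [7] gave the first structure with polylogarithmic query and update times. It was derandomized and improved in [11, 19, 9]. (A further trade-off of Wang [25] is reported as invalid in its arXiv version.) For halfspace reporting and for general $k$, the best query time with polylogarithmic updates is $O(\log^2n/\log\log n+k)$, due to Chan [8] and to de Berg and Staals [13]. All these deletion bounds are amortized. To our knowledge, no structure with polylogarithmic worst-case update and query times was known, even for $k=1$.

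| | Query | Insert | Delete |
|---|---|---|---|
| Bentley and Saxe [5] | $O(\log^2n)$, $k=1$ | $O(\log^2n)$ * | Not supported |
| Agarwal and Matoušek [2] | $O(\log n)$, $k=1$ | $O(n^\varepsilon)$ * | $O(n^\varepsilon)$ * |
| Chan [7] | $O(\log^2n)$, $k=1$ | $O(\log^3n)$ † | $O(\log^6n)$ † |
| Chan [9] | $O(\log^2n)$, $k=1$ | $O(\log^2n)$ * | $O(\log^4n)$ * |
| de Berg and Staals [13] | $O(\frac{\log^2n}{\log\log n}+k)$ | $O(\log^{3+\varepsilon}n)$ * | $O(\log^{5+\varepsilon}n)$ * |
| Iacono and Nekrich [18] | $O(\log n)$, $k=1$ | $O(\log^{1+\varepsilon}n)$ * | Not supported |
| Theorem 1 | $O(\log^2n)$, $k=1$ | $O(\log^5n)$ | $O(\log^5n)$ |
| Theorem 3 | $O(\log n+k)$ | $\log^{O(1)}n$ | $\log^{O(1)}n$ |

Table 1: Online bounds. An asterisk marks amortized bounds and a dagger marks expected amortized bounds.

**Our Results.** All our bounds are deterministic and worst-case, and all our structures use $n\log^{O(1)}n$ space.

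1. We answer planar nearest neighbor queries and 3-d extreme point queries in $O(\log^2n)$ time with $O(\log^5n)$ update time.
2. Our main result answers planar $k$-nearest neighbor queries, and 3-d halfspace reporting queries with output size $k$, in $O(\log n+k)$ time with polylogarithmic update time. Extreme point queries take $O(\log n)$ time.
3. We maintain the diameter and the bichromatic closest pair in the plane with polylogarithmic update time. The earlier bounds [15, 9, 10] are amortized.

The exponent of the update time in the main result is large, and we have not optimized it. We do not settle whether all operations can take $O(\log n)$ time [14].

We divide the points into *blocks* by age. As in [7], a block does not repair its Voronoi diagram after a deletion. It *evicts* some points, which are then inserted again as new. Evictions cause rebuilding, and rebuilding causes more evictions. Section 2 gives a schedule that bounds this feedback within every update.

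The next obstacle is that each block needs its own point location. On a pointer machine, general planar point location cannot be cascaded in near-linear space [12]. Iacono and Nekrich avoid this barrier by skipping a subset once it is certified not to contain the answer. We keep their principle but need different certificates, because theirs use whole Voronoi cells, and one deletion can change $\Omega(n)$ cells.

We keep only the *spoke* of a cell, the segment from its bottom vertex to its top vertex. Voronoi cells meet any horizontal line in the same order as the $x$-coordinates of their sites. So testing $q$ against a spoke acts as one comparison in a binary search on that order. A spoke stays inside its cell when other sites are deleted, and four sites certify its vertical extent. Section 3 turns these facts into an $O(\log n)$-time search. Section 4 treats general $k$, and Section 5 treats closest and farthest pairs.

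## 2 Basic Worst-Case Structure

We first describe the schedule with blocks as black boxes (§2.1), since we will use it with several kinds of blocks. The first kind is described in §2.2.

### 2.1 Overview

Table 2, at the end of the paper, lists the main notation.

**Planes.** We maintain a set $H$ of $n$ non-vertical planes in $\mathbb R^3$, viewed as affine functions of $q=(x,y)$. The planes of $H$ are *current*. A plane $h$ is *below* a point $v=(q,z)$ if $h(q)\le z$, and *strictly below* it if $h(q)<z$.

The lifting $p\mapsto |p|^2-2p\cdot q$ turns the $k$ nearest neighbors of $q$ into the $k$ lowest planes at $q$. By duality, extreme point and halfspace queries in $\mathbb R^3$ ask for the lowest plane at $q$ and for the planes below $v$, in one of two mirrored instances. We assume that the planes are in general position, which symbolic perturbation ensures. Ties at query points are allowed.

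We use the real RAM together with the standard word RAM operations on $O(\log n)$-bit integers. Coordinates are never converted to integers.

**Capacity.** By global rebuilding [23], it suffices to describe a structure that starts empty and accepts $N$ updates. When there are $n_0$ planes, we start a new instance with $N=2n_0$. During the next $n_0/4$ updates it receives these updates and four old planes per update. It then replaces the previous instance, and the process repeats. The instance that answers queries always has $n=\Theta(N)$. With polylogarithmic update time, its space is $N\log^{O(1)}N$.

**Copies and evictions.** The $t$-th update is processed in *round* $t$. Every current plane has exactly one *live copy*, whose *stamp* is the round that created it. An insertion creates a live copy, and a deletion kills one. To *evict* a live copy is to kill it and create a new live copy of the same plane, stamped with the present round. Evicting a dead copy does nothing. Evictions do not change $H$.

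**Blocks.** Fix a power of two $b\ge2$ and let $L=\lceil\log_bN\rceil$. For $0\le i\le L$ define
$$u_i=2b^i,\qquad t_i(t)=\max\{0,\;u_i(\lfloor t/u_i\rfloor-1)\}.$$
For $t\le N$ we have $0=t_L(t)\le\dots\le t_0(t)\le t$. After round $t$, the *active block* of level $i<L$ is responsible for the stamps in $(t_{i+1}(t),t_i(t)]$. The live copies with later stamps come from at most three rounds and form the *buffer*.

The interval of level $i$ changes only at multiples of $u_i$. For $j\ge2$, the block that is active for $ju_i\le t<(j+1)u_i$ has an interval of length less than $2bu_i$, which ends at $\beta=(j-1)u_i$. We prepare this block in rounds $\beta+1,\dots,\beta+u_i$, and we dismantle it in the $u_i$ rounds after it is replaced. At most three blocks of each level exist at a time, so we can give the block the *name* $(i,j\bmod3)$.

The construction scans the copies with stamps in the interval. Those that are live when scanned become the *members* of the block. We identify a member with its plane and call it *live* as long as that copy is live. Every current plane is thus either in the buffer or a live member of exactly one active block.

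Given parameters $P$ and $E$, let $\tau=4LE$, and let $M=2b\tau u_i$ for a block of level $i$. We require the following whenever the interval contains at most $M$ copies.

- **(B1)** The construction takes $O(MP)$ time and makes at most $M/(16bL)$ evictions.
- **(B2)** The block has a *handler* that processes the deletion of a plane in $O(EP)$ time with at most $E$ evictions.
- **(B3)** Dismantling takes $O(MP)$ time and makes no evictions.

It must be possible to suspend construction and dismantling after every $O(P)$ steps and after every eviction. A block may evict any copy with stamp at most $\beta$, including members of older blocks. Handlers are called for deletions only, never for evictions.

**Lemma 1.** *The blocks can be scheduled so that every round creates at most $\tau$ copies and spends $O(bL^2EP)$ time on blocks. After every round, each active block has handled all deletions made after its round $\beta$.*

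*Proof.* By induction, no earlier round created more than $\tau$ copies, so the bounds $M$ are valid. Consider a block of level $i$ and write $u=u_i$.

In each of its first $u/2$ rounds we run the construction until it has made $2E$ evictions or used $\gamma b\tau P$ time, where $\gamma$ is a large constant. The construction makes at most $M/(16bL)=Eu/2$ evictions, so the first limit is reached in at most $u/4$ rounds. It takes $O(b\tau uP)$ time, so the second limit is reached in fewer than $u/4$ rounds. Hence it finishes within $u/2$ rounds.

In each of the next $u/2$ rounds the block handles its two oldest pending deletions. Initially at most $u/2$ are pending, and at most one arrives per round. So none is pending when the block becomes active. An active block handles each deletion immediately. Dismantling is spread evenly over $u$ rounds.

In one round, a level uses $O(b\tau P)$ time. It makes at most $2E$ evictions for its new block and at most $E$ for its active block. The round therefore creates at most $3LE+1\le\tau$ copies. ∎

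### 2.2 Cutting blocks

The blocks in this subsection are Chan's pruned hierarchies of shallow cuttings [7, 9], with the pruning rule of Kaplan et al. [19]. The gradual eviction of lists comes from the conference version of [7]; see also [25].

A *prism* is the set of points lying on or vertically below a possibly unbounded triangle. We also count $\mathbb R^3$ as a prism. The *conflict list* of a prism consists of the planes that meet it.

**Lemma 2** (Chan [9, Lemma 4.1], based on [11]). *There are constants $\rho>1$ and $c,c'\ge1$ with the following property. Let $F$ be a set of at most $m$ planes and let $1\le k\le m$. Suppose we are given at most $c'm/(\rho k)$ prisms with their conflict lists, each of size at most $c\rho k$. In $O(m+(m/k)\log(m/k))$ deterministic time we can compute at most $c'm/k$ prisms with their conflict lists, each of size at most $ck$. The new prisms cover every point of the given prisms that has at most $k$ planes of $F$ strictly below it.*

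**Construction.** Fix a depth $K\ge1$. Let $F_0$ be the set of members, and let $s\ge0$ be the smallest integer with $2K\rho^s\ge|F_0|$. Set $k_j=2K\rho^{s-j}$ and $\Gamma_0=\{\mathbb R^3\}$. For $j=1,\dots,s$:

1. Obtain $\Gamma_j$ from $\Gamma_{j-1}$ by Lemma 2, with $F=F_{j-1}$, $m=k_0$ and $k=k_j$.
2. Obtain $F_j$ from $F_{j-1}$ by removing the planes that meet more than $C_1$ prisms of $\Gamma_1,\dots,\Gamma_j$. Evict these members.

A prism of $\Gamma_j$ *lists* the planes of $F_j$ that meet it. Each member is in at most $C_1+1$ lists, and all live members are in $F_s$. We also build a point location structure [21] for the projected lower envelope of $F_s$.

The construction takes $O(M\log N)$ time. Each iteration has at most $cc'k_0=O(M)$ conflicts, so $O(M\log N/C_1)$ members are evicted. We choose $C_1=\Theta(bL\log N)$ to make this at most $M/(32bL)$, half of what (B1) allows.

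**Handler.** Every list has a pointer, initially at its start. When a member is deleted, in each list containing it we evict the next $\lceil2c\rho\rceil$ entries and move the pointer past them. Thus $E=O(C_1)$.

**Lemma 3.** *Consider an active block, a point $v$, and an index $j$. Suppose that $j=0$ or that at most $k_j/2$ current planes are strictly below $v$. If some live member is below $v$, then some prism of $\Gamma_j$ contains $v$. Every such prism lists all planes of $F_s$ that are below $v$.*

*Proof.* A prism containing $v$ meets every plane below $v$, which gives the last claim. Suppose the first claim fails. Then for some $1\le i\le j$, a prism $\Delta\in\Gamma_{i-1}$ contains $v$ and no prism of $\Gamma_i$ does. By Lemma 2, more than $k_i$ planes of $F_{i-1}$ are strictly below $v$. All are listed by $\Delta$, and more than $k_i/2$ of them have been deleted. These deletions moved the pointer of $\Delta$ past all of its at most $c\rho k_i$ entries. The live member below $v$ is one of those entries, so it was evicted, a contradiction. ∎

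**Queries.** Take $b=2$ and $K=1$. After every round we rebuild a point location structure for the envelope of the buffer. A query finds a lowest plane at $q$ in the buffer and in the set $F_s$ of each active block. It returns the lowest current plane among these.

**Correctness.** Let $h$ be a lowest current plane at $q$, and suppose that it is a live member of a block. By Lemma 3 with $v=(q,h(q))$, some prism of $\Gamma_s$ lists both $h$ and the plane $g$ found in this block. That list has at most $2c$ entries, so deleting $g$ would have evicted $h$. Hence $g$ is current, and $g(q)\le h(q)$.

**Running time.** We have $L,P=O(\log N)$ and $E=O(\log^2N)$. The buffer has $O(\log^3N)$ planes. Lemma 1 now gives the following.

**Theorem 1.** *There is a deterministic structure that maintains $n$ planes with $O(\log^5n)$ worst-case update time and finds a lowest plane at a query point in $O(\log^2n)$ time. The query algorithm inspects the point only through signs of affine functions.*

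## 3 Optimal Query Time

From now on $b=\Theta(\log N)$, so $L=O(\log N/\log\log N)$. We can therefore spend $O(\log\log N)$ time per block. In §3.1 we state three invariants and derive the search from them. We then show how to compute spokes (§3.2), how to access the stored information (§3.3), and how to maintain the invariants (§3.4).

### 3.1 Overview

To avoid unbounded cells we work inside the square $Q=[-\Omega,\Omega]^2$, where $\Omega$ is a symbolic, arbitrarily large number. Every query point lies in $Q$.

Write $h\prec g$ if $h$ has a larger coefficient of $x$ than $g$, with ties broken by insertion time. This is the order in which planes appear on a lower envelope along any line $y=\text{const}$. Searching in slope order is familiar from planar convex hulls [24].

For a block whose interval ends at $\beta$, let $\Lambda$ be the set of planes whose live copies have stamps at most $\beta$. It contains the live members of this block and of all older blocks. After round $\beta$, the set $\Lambda$ only shrinks.

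**Spokes and witnesses.** Each member $p$ has an *extent* $Y(p)$, which is a closed, possibly empty interval. It has a *spoke*, which is a segment $\{(\sigma_p(y),y):y\in Y(p)\}$. (We borrow the word from Kirkpatrick [20], who subdivides Voronoi cells by segments.) It also has at most four *witnesses*, which are planes. Active blocks satisfy:

- **(I1)** At every point of its spoke, a member $p$, live or not, is at least as low as every plane of $\Lambda$.
- **(I2)** If $p$ is live, $q=(x,y)\in Q$ and $y\notin Y(p)$, then some witness $w$ of $p$ is current and has $w(q)<p(q)$.

**Lemma 4.** *Let $g$ be a member, let $h\in\Lambda$, and let $q=(x,y)$ with $y\in Y(g)$. If $x\ge\sigma_g(y)$ and $h\preceq g$, or if $x\le\sigma_g(y)$ and $h\succeq g$, then $h(q)\ge g(q)$.*

*Proof.* By (I1), the function $h-g$ is nonnegative at $(\sigma_g(y),y)$. In both cases it does not decrease as we move horizontally from there to $q$. ∎

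**Buckets and guards.** For any plane $p$, let $\operatorname{rank}_\beta(p)$ be the number of planes $h\preceq p$ inserted in rounds $1,\dots,\beta$, whether or not they were later deleted. Evictions are not counted. The same definition applies to two sentinels $\pm\infty$ at the ends of the order.

For $0\le e\le L$, an *$e$-bucket* consists of the members with nonempty extent that share a value of $\lfloor\operatorname{rank}_\beta(p)/b^e\rfloor$. For $e\ge1$ it splits into $b$ possibly empty $(e-1)$-buckets, its *children*. The endpoints of the extents in a bucket cut the $y$-axis into points and open intervals, which we call *atoms*.

A nonempty bucket with $e\ge1$ has one *slot* for each pair of an atom and a child. A slot is either empty or holds two *guards* $g^-\preceq g^+$. These are members of the child whose extents contain the atom. Active blocks satisfy:

- **(I3)** Every guard is current. If a live member $h$ of the child has an extent containing the atom, then the slot is nonempty and $g^-\preceq h\preceq g^+$.

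For each atom, the bucket keeps its at most $2b$ guards in an array sorted by $\prec$.

**The search procedure.** The procedure $\mathit{Search}(q,z)$ takes a point $q=(x,y)$ and a threshold $z$. In this section $z=-\infty$; finite thresholds are used in Section 4.

The procedure keeps an open interval $(l,r)$ of the order $\prec$, initially $(-\infty,+\infty)$. It visits the active blocks from newest to oldest and carries the interval from each block to the next. In a block that ends at $\beta$, write $\omega=\operatorname{rank}_\beta(r)-\operatorname{rank}_\beta(l)$. One *step* is as follows.

1. Let $e$ be the smallest positive integer with $\omega\le b^e$. The ranks in $(\operatorname{rank}_\beta(l),\operatorname{rank}_\beta(r)]$ belong to at most two $e$-buckets. From each nonempty one, fetch the guard array of the atom containing $y$.
2. While these arrays have guards in $(l,r)$, *examine* the median such guard $g$:
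   - If $g(q)\le z$, output $g$ and move to the next block.
   - Otherwise set $l=g$ if $x\ge\sigma_g(y)$, and set $r=g$ if not.
3. Recompute $\omega$. If $1\le\omega<b^{e-1}$, perform another step in this block. Otherwise move to the next block.

**Correctness.**

**Lemma 5.** *Let $h$ be a live member of an active block $B$, with $y\in Y(h)$. Then $\mathit{Search}(q,z)$ either outputs a guard of $B$ or examines a guard $g$ with $z<g(q)\le h(q)$.*

*Proof.* Suppose that no guard of $B$ is output. We claim that $h\notin(l,r)$ when the search leaves $B$.

Otherwise, consider the last step in $B$. One of its two buckets contains $h$. By (I3), the fetched array has guards $g^-\preceq h\preceq g^+$ that lie in a single $(e-1)$-bucket. At the end of the step neither is in $(l,r)$, so $g^-\preceq l\prec h\prec r\preceq g^+$. Therefore
$$1\le\omega\le\operatorname{rank}_\beta(g^+)-\operatorname{rank}_\beta(g^-)<b^{e-1},$$
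and the search would have stayed in $B$. This proves the claim.

So some examined guard $g$ with $g(q)>z$ removed $h$ from the interval. It belongs to $B$ or to a newer block, and the set $\Lambda$ of that block contains $h$. Lemma 4 gives $g(q)\le h(q)$. ∎

To find a lowest plane at $q$, we query the buffer, run $\mathit{Search}(q,-\infty)$, and return the lowest plane seen. All planes seen are current by (I3). If a lowest plane $h$ is a live member of a block, then $y\in Y(h)$ by (I2). Lemma 5 then shows that we see a plane at least as low.

**Running time.**

**Lemma 6.** *The search performs at most $2L$ steps.*

*Proof.* The number $\omega$ counts the planes $h$ inserted by round $\beta$ with $l\prec h\preceq r$. The interval only shrinks and $\beta$ only decreases, so $\omega$ and $e$ never increase. Each step either leaves a block or is followed by a step with smaller $e$. There are at most $L$ blocks, and $1\le e\le L$. ∎

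Apart from fetching ranks and arrays, a step consists of binary searches and takes $O(\log b+\log L)=O(\log\log N)$ time.

### 3.2 Computing spokes

For a set $S$ of planes and $p\in S$, let
$$\mathit{Cell}(S,p)=\{q\in Q:\ p(q)\le h(q)\text{ for all }h\in S\}.$$
The next lemma uses multidimensional parametric search; compare Norton, Plotkin and Tardos [22]. We include the proof because we also need the witnesses.

**Lemma 7.** *Suppose that an algorithm finds a lowest plane of $S$ at a given point in time $T$, and inspects the point only through signs of affine functions. Given $p\in S$, in $T^{O(1)}$ time we can compute:*

- *the projection $Y$ of $\mathit{Cell}(S,p)$ on the $y$-axis;*
- *if $Y\neq\emptyset$, a segment in the cell that projects bijectively onto $Y$;*
- *at most four planes of $S$ such that, at every $(x,y)\in Q$ with $y\notin Y$, one of them is strictly lower than $p$.*

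*Proof.* For $p\in S'\subseteq S$ define the lexicographically ordered key
$$\kappa_{S'}(q)=\Bigl(p(q)-\min_{h\in S'}h(q),\ -y,\ -x\Bigr).$$
The first component is convex. Hence the key at any point of a segment is at most the larger of the keys at its ends. Keys only increase as $S'$ grows.

Say that $S'$ *settles* a flat $\Phi$ of the $xy$-plane if $\kappa_{S'}$ and $\kappa_S$ have the same minimum on $\Phi\cap Q$. Starting with $S'=\{p\}$, we add planes until the whole $xy$-plane is settled. A single point is settled by adding the algorithm's answer there.

To settle a line or the whole plane $\Phi$, let $\mu$ be the unknown minimum of $\kappa_S$ on $\Phi\cap Q$. We simulate the algorithm and choose the outcomes of its tests. Let $R$ be the convex set of points of $\Phi\cap Q$ consistent with the outcomes so far. We maintain that $\kappa_{S'}\ge\mu$ on $(\Phi\cap Q)\setminus R$. If $R$ becomes empty, then $\Phi$ is settled and we stop.

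Suppose the algorithm tests an affine function $f$. If $f$ has constant sign on $R$, we return that sign. Otherwise its zero set in $\Phi$ is a flat $\Phi'$ of one lower dimension that meets $Q$. We settle $\Phi'$ recursively, so that $\kappa_{S'}\ge\mu$ on $\Phi'\cap Q$. We then find the minimizer $a$ of $\kappa_{S'}$ on $\Phi\cap Q$ by linear programming.

If $f(a)=0$, then $\Phi$ is settled and we stop. Otherwise we return the sign of $f(a)$. For any $q\in\Phi\cap Q$ with a different sign, the segment $qa$ meets $\Phi'$. Thus $\mu\le\max\{\kappa_{S'}(q),\kappa_{S'}(a)\}=\kappa_{S'}(q)$, and the invariant is preserved. When the simulation ends, its answer is a lowest plane throughout $R$. Adding it to $S'$ settles $\Phi$.

The recursion has depth two, takes $T^{O(1)}$ time, and adds $O(T^2)$ planes. Since a key determines its point, $\kappa_{S'}$ and $\kappa_S$ now have the same minimizer in $Q$.

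If the first component of the minimum is positive, then $\mathit{Cell}(S',p)$ is empty. By Helly's theorem, three planes of $S'$ already make it empty. Otherwise the minimizer is a topmost point of both $\mathit{Cell}(S,p)$ and $\mathit{Cell}(S',p)$. By Helly's theorem, two planes of $S'$ exclude all points of $Q$ with larger $y$. In either case we find these planes by exhaustive search.

A bottommost point and two more planes are found symmetrically. The segment joining the two points lies in the cell by convexity. If $Y$ is a single value, we use just one of the points. ∎

### 3.3 Data structures needed

**Searching in $\Lambda$.** For each dyadic interval of stamps we keep an instance of Theorem 1, created on first use. It stores the planes whose live copies have stamps in that interval. Creating or killing a copy updates $O(\log N)$ instances. Any set $\Lambda$ is the union of $O(\log N)$ of them, so Lemma 7 applies to $\Lambda$ with $T=O(\log^3N)$.

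**Ranks.** We keep all inserted planes in a balanced tree ordered by $\prec$, with subtree sizes, made persistent by path copying. It gives any $\operatorname{rank}_\beta(p)$ in $O(\log N)$ time.

While a block of level $i$ is active, the values $t_{i'}(t)$ for $i'\ge i$ do not change. They are known in advance and are at most $\beta$. So each member stores its rank for each of them, and the block stores the ranks of the sentinels. The search then obtains the ranks of $l$ and $r$ in constant time.

**Locating $y$ in all blocks.** One leaf-oriented balanced tree holds the endpoints of the extents of all existing blocks, each tagged with the name of its block. A node stores a $3L$-bit mask of the names in its subtree and, for each of these names, its last endpoint there. An update takes $O(L\log N)$ worst-case time.

At the start of a search we split the endpoints that are at most $y$ into $O(\log N)$ subtrees and scan these from right to left. A mask operation gives the names that appear in a subtree for the first time. Each is extracted in $O(\log L)$ time. This yields the predecessor of $y$ in every block in $O(\log N+L\log L)=O(\log N)$ total time.

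**Locating $y$ in a bucket.** A static set of $m$ word-size keys can be preprocessed deterministically in $O(m\log m)$ time for constant-time lookups [17]. We use such a dictionary to reach the nonempty buckets of a block.

We number the distinct endpoints of the block in sorted order. Each bucket stores the numbers of its own endpoints in an x-fast trie [26], again built from these dictionaries. Given the predecessor of $y$ in the block, the trie finds its predecessor in the bucket in $O(\log\log N)$ time. One more comparison identifies the atom.

Each step therefore takes $O(\log\log N)$ time. By Lemma 6, $\mathit{Search}$ takes $O(\log N)$ time.

### 3.4 Update time

The danger is that a single plane serves as a witness or a guard too often. We cap the number of its uses, in the spirit of the bounded-degree neighbor pointers of [10].

Each block records the *load* of a plane, which is the number of times the block has chosen it as a witness or a guard. It also records where the plane was chosen. Loads never decrease. When the load of a plane reaches $C_2=448b^2L^2$, the plane is *saturated*. If it is in $\Lambda$, we evict its live copy before making any further choice.

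**Construction.** We scan the copies of the interval. For each copy $p$ that is live at its turn, we apply Lemma 7 to the present set $\Lambda$, without suspending the computation. This gives the extent, spoke and witnesses of $p$.

Next we build the buckets and the structures of §3.3. We also form a *pool*, which initially holds the unsaturated members with nonempty extent. A member leaves the pool when it becomes saturated or when its deletion is handled.

Finally we *fill* every slot. To fill a slot, we consider the pool members of its child whose extents contain its atom. The first and last of these under $\prec$ become the guards. If there are none, the slot is empty. Each bucket keeps a segment tree on the extents of its pool members, with the list at each node in a balanced tree ordered by $\prec$. Fills and removals from the pool then take polylogarithmic time.

A saturated plane is neither in $\Lambda$ nor in the pool, so no load exceeds $C_2$. A bucket with $m\ge1$ members has at most $5m$ atoms. The construction therefore makes at most $4M+10bLM\le14bLM$ choices. It makes at most $14bLM/C_2=M/(32bL)$ evictions, again half of what (B1) allows.

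**Handler.** When $h$ is deleted, we remove it from the pool and evict every member that has $h$ as a witness. We refill every slot in which $h$ is a guard and update the affected arrays. A refill saturates at most two planes, so $E=2C_2$ suffices.

**Correctness.** Invariant (I1) holds when a spoke is computed, and it persists because $\Lambda$ only shrinks. An active block has handled all deletions, so its guards and the witnesses of its live members are current. Together with Lemma 7 this gives (I2). The pool only shrinks, and it always contains every live member with nonempty extent. Such a member was therefore considered whenever one of its slots was filled, which gives (I3).

Dismantling removes the block's endpoints from the shared tree. Conditions (B1)–(B3) hold with polylogarithmic $P$ and $E$. By Lemma 1, a round creates and kills only polylogarithmically many copies. The buffer and the dyadic instances thus also cost polylogarithmic time per round.

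**Theorem 2.** *There is a deterministic structure that maintains $n$ planes with $\log^{O(1)}n$ worst-case update time and finds a lowest plane at a query point in $O(\log n)$ time.*

## 4 Reporting the $k$ Nearest Neighbors

We now combine the two kinds of blocks. The cuttings provide short lists that contain the answer, and the spokes and witnesses lead us to those lists. As in [6], we first find a threshold with a suitable number of planes below it. We replace the random sample used there by centerpoints, as in the construction of weak $\varepsilon$-nets [4].

**Data Structure.** Keep $b=\Theta(\log N)$ and set
$$K_0=L(C_1+\lceil\log N\rceil),\qquad K=4K_0(L+1).$$
Both are polylogarithmic, and $C_1$ does not depend on $K$. A block first builds the cuttings of §2.2 with depth $K$. It then builds spokes and guards for the members that are still live, all of which belong to $F_s$. Each part uses half of the eviction allowance. A deletion runs both handlers.

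For $g\in F_s$, consider the prisms of $\Gamma_j$ that list $g$. Let $\mathit{Top}_j(g,q)$ be the list of the one that reaches highest on the vertical line through $q$. If none meets the line, the list is empty.

**Lemma 8.** *Let $v=(q,z)$ and $j$ be as in Lemma 3, and let $g\in F_s$ be below $v$. Then $\mathit{Top}_j(g,q)$ contains every live member below $v$.*

*Proof.* If there is such a member, Lemma 3 gives a prism that contains $v$ and lists $g$. The highest prism listing $g$ then also contains $v$, so it lists all planes of $F_s$ below $v$. ∎

A *table* is an arrangement of polylogarithmically many lines, with a point location structure and polylogarithmic data for each face of every dimension. It is built in polylogarithmic time and searched in $O(\log\log N)$ time.

For each $g\in F_s$ we store a table that returns $\mathit{Top}_s(g,q)$. Its lines come from the prisms of $\Gamma_s$ that list $g$: we project their sides and the pairwise intersections of their top planes.

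A *dependent* of a plane $w$ is a member of an existing block that has $w$ as a witness, tagged with the name of that block. A plane has at most $3LC_2$ dependents. Dismantling a block removes its members from these records.

We cut every list into as few *groups* of at most $\lceil2cK\rceil$ planes as possible. A list of $\Gamma_s$ is thus a single group. The buffer forms one additional group. Each group has a table whose lines are $h=h'$, for all pairs among its planes and their dependents. On each face these planes have a fixed order, and we store:

1. The live members of the group, in a sorted array.
2. For each block name, the lowest dependent with that name, if any. We also keep these dependents in sorted order, with a mask of the names in each prefix.
3. A *center* of the $4K_0$ lowest live members, if the group has that many.

A center of a set $X$ of $4K_0$ planes is a centerpoint of their coefficient vectors in $\mathbb R^3$. That is, every closed halfspace containing the center contains at least $K_0$ of the vectors. It exists by the centerpoint theorem and can be computed in polynomial time. Viewed as a plane $a$, the center satisfies, for every $q$,
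$$|\{h\in X:h(q)\le a(q)\}|\ge K_0\qquad\text{and}\qquad a(q)\le\max_{h\in X}h(q).\tag{1}$$
We keep the set $A$ of all centers of all existing tables in a separate instance of Theorem 2.

**Updates.** Tables are created during construction and removed during dismantling, together with their centers. This keeps $P$ polylogarithmic.

When a copy of a plane dies, or the plane gains or loses a dependent, we mark the tables of the groups that contain it. There are $O(LC_1)$ of these. At the end of the round we rebuild the marked tables and the table of the buffer, and we update $A$. A round has polylogarithmically many such events, and rebuilding a table causes no new ones. Each round therefore takes polylogarithmic time. Afterwards every center in $A$ is defined by current planes.

**Threshold.** Let $z=\min_{a\in A}a(q)$, which we find in $O(\log N)$ time. Since $n=\Theta(N)$, we may assume $n\ge K$; otherwise $n$ is bounded by a constant.

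**Lemma 9.** *The value $z$ is finite. At least $K_0$ current planes are below $v=(q,z)$, and fewer than $K$ are strictly below it.*

*Proof.* Let $z'$ be the $K$-th smallest value of a current plane at $q$. At least $K=4K_0(L+1)$ current planes are below $(q,z')$, and fewer than $K$ are strictly below it. So $4K_0$ of those below it are live in the buffer or in a single active block. They lie in one group, by Lemma 3 with $j=s$ in the case of a block.

By (1), the center $a$ stored in that group for the face containing $q$ has $a(q)\le z'$. Hence $z\le z'$, which gives finiteness and the upper bound. The lower bound is (1) for the center that attains $z$. ∎

**Finding the lists.** Call a current plane *low* if it is below $v$.

**Lemma 10.** *In $O(\log N)$ time we can find at most one group per active block so that these groups and the buffer contain the live copies of all low planes.*

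*Proof.* To *open* a group, we locate $q$ in its table and binary search for $z$ among the sorted dependents. This gives the mask of the blocks that have one of these dependents below $v$. Each such block that is active and not yet *reached* becomes reached, with that dependent as its *entry plane*.

We begin by running $\mathit{Search}(q,z)$. Every block that outputs a guard becomes reached, with that guard as its entry plane. We then open the buffer. For every reached block, with entry plane $g$, we open $\mathit{Top}_s(g,q)$.

The masks let us skip blocks already reached in constant time. At most $L+1$ groups are opened and at most $L$ names are extracted, each in $O(\log\log N)$ time. The total is $O(\log N)$.

An entry plane belongs to the set $F_s$ of its block and is below $v$. By Lemmas 8 and 9, the group opened for a reached block contains all of its low live members.

It remains to show that the block $B$ of a low live member $h$ is reached. We use induction on the value $h(q)$. If $y\in Y(h)$, then the search outputs a guard of $B$ by Lemma 5, because $z<g(q)\le h(q)$ is impossible.

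Otherwise (I2) gives a current witness $w$ of $h$ with $w(q)<h(q)$. The plane $w$ is low. Its live copy is in the buffer or, by induction, in a reached block. In both cases it lies in an opened group. Since $h$ is a dependent of $w$ and is below $v$, the block $B$ is reached no later than when that group is opened. ∎

**Queries.** The $k$ smallest elements of $m$ sorted arrays can be selected in $O(m+k)$ time [16]. We apply this to the arrays of live members stored for $q$, using the buffer and one list per active block. These arrays are disjoint and contain only current planes.

*Case 1, $k\le K_0$.* We use the groups of Lemma 10. They contain all low planes, and by Lemma 9 there are at least $k$ low planes. Selection therefore returns the $k$ lowest planes of $H$. The total time is $O(\log N+k)$.

*Case 2, $k>K_0$.* In each active block we find a lowest plane $g$ of $F_s$ at $q$ by point location. Let $j$ be the largest index with $k_j\ge2k$, or $j=0$ if there is none. We find $\mathit{Top}_j(g,q)$ by scanning the prisms that list $g$. Over all blocks this takes $O(L(\log N+C_1))=O(k)$ time.

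Apply Lemma 8 at the height of the $k$-th lowest current plane. If a block has a live member below that point, then $g$ is below it too, so the chosen list contains all such members. Each chosen list has $O(k+K)$ planes and hence $O(1+k/K)$ groups. Searching all their tables takes $O(L(1+k/K)\log\log N)=O(k)$ time. Selection takes $O(k)$ time as well.

To report all planes below a given point, we ask for the $k'$ lowest planes with $k'=\lceil\log n\rceil$. We double $k'$ until some returned plane is not below the point or all planes have been returned. The costs form a geometric series.

**Theorem 3.** *There is a deterministic structure of size $n\log^{O(1)}n$ that maintains $n$ planes in $\mathbb R^3$ with $\log^{O(1)}n$ worst-case time per insertion or deletion. It reports the $k$ lowest planes at a query point, or all $k$ planes below a query point, in $O(\log n+k)$ worst-case time. The same bounds hold for $k$-nearest neighbor and disk range reporting queries in the plane, and for halfspace range reporting and extreme point queries ($k=1$) in $\mathbb R^3$.*

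## 5 Closest and Farthest Pairs

Eppstein [15] and Chan [10] reduce the dynamic bichromatic closest pair problem to dynamic nearest neighbor searching, with amortized bounds. Lemma 1 gives a worst-case reduction. Consider red and blue points with an arbitrary symmetric distance function. Suppose that a nearest neighbor structure takes worst-case time $T=T(n)$ per operation, where $T$ is nondecreasing and $T(2n)=O(T(n))$.

**Data Structure.** We apply §2.1 to the points, with $b=2$. For each color we keep nearest neighbor structures for the dyadic intervals of stamps, as in §3.3.

A block gives each member a *partner*, its nearest point of the other color in the present set $\Lambda$, if there is one. These pairs are stored in a heap ordered by distance. A point that has been chosen as a partner $32L$ times is evicted. The handler removes all pairs containing the deleted point and evicts the members that had it as their partner. Conditions (B1)–(B3) hold with $E=32L$ and $P=O(T\log N)$.

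After every round we pair each buffer point with its nearest current point of the other color. We report the closest pair among these pairs and the minima of the active heaps.

**Correctness.** All these pairs consist of current points. Let $\{p,p'\}$ be a closest bichromatic pair, where the live copy of $p$ is at least as recent as that of $p'$. If $p$ is in the buffer, its pair is optimal. Otherwise $p$ is a live member of an active block, and $p'$ was in $\Lambda$ when the partner of $p$ was chosen. That partner is at least as close to $p$ as $p'$ is. It is also current, since $p$ has not been evicted. So an optimal pair is in the heap.

By Lemma 1 the blocks cost $O(T\log^4N)$ time per round, which dominates the remaining work. For the diameter we insert each point in both colors and negate the distances. Theorem 1 supplies both the nearest and the farthest neighbor structure.

**Theorem 4.** *A nearest neighbor structure with worst-case operation time $T(n)$ as above yields a bichromatic closest pair structure with $O(T(n)\log^4n)$ worst-case update time. In particular, the Euclidean bichromatic closest pair and the diameter of a planar point set can be maintained deterministically in $O(\log^9n)$ worst-case time per update.*

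## References

1. P. Afshani and T. M. Chan. Optimal halfspace range reporting in three dimensions. *SODA*, 2009.
2. P. K. Agarwal and J. Matoušek. Dynamic half-space range reporting and its applications. *Algorithmica* 13, 1995.
3. S. R. Allen, L. Barba, J. Iacono, and S. Langerman. Incremental Voronoi diagrams. *Discrete Comput. Geom.* 58, 2017.
4. N. Alon, I. Bárány, Z. Füredi, and D. J. Kleitman. Point selections and weak ε-nets for convex hulls. *Combin. Probab. Comput.* 1, 1992.
5. J. L. Bentley and J. B. Saxe. Decomposable searching problems I: Static-to-dynamic transformation. *J. Algorithms* 1, 1980.
6. T. M. Chan. Random sampling, halfspace range reporting, and construction of (≤k)-levels in three dimensions. *SIAM J. Comput.* 30, 2000.
7. T. M. Chan. A dynamic data structure for 3-d convex hulls and 2-d nearest neighbor queries. *J. ACM* 57, 2010. Conference version in *SODA*, 2006.
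8. T. M. Chan. Three problems about dynamic convex hulls. *Int. J. Comput. Geom. Appl.* 22, 2012.
9. T. M. Chan. Dynamic geometric data structures via shallow cuttings. *Discrete Comput. Geom.* 64, 2020. Numbering follows arXiv:1903.08387.
10. T. M. Chan. Dynamic generalized closest pair: Revisiting Eppstein's technique. *SOSA*, 2020.
11. T. M. Chan and K. Tsakalidis. Optimal deterministic algorithms for 2-d and 3-d shallow cuttings. *Discrete Comput. Geom.* 56, 2016.
12. B. Chazelle and D. Liu. Lower bounds for intersection searching and fractional cascading in higher dimension. *J. Comput. Syst. Sci.* 68, 2004.
13. S. de Berg and F. Staals. Dynamic data structures for k-nearest neighbor queries. *Comput. Geom.*, 2023. arXiv:2109.11854.
14. E. D. Demaine, J. S. B. Mitchell, and J. O'Rourke (eds.). The Open Problems Project, Problem 63: Dynamic planar nearest neighbors.
15. D. Eppstein. Dynamic Euclidean minimum spanning trees and extrema of binary functions. *Discrete Comput. Geom.* 13, 1995.
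16. G. N. Frederickson and D. B. Johnson. The complexity of selection and ranking in X+Y and matrices with sorted columns. *J. Comput. Syst. Sci.* 24, 1982.
17. T. Hagerup, P. B. Miltersen, and R. Pagh. Deterministic dictionaries. *J. Algorithms* 41, 2001.
18. J. Iacono and Y. Nekrich. Incremental planar nearest neighbor queries with optimal query time. *SoCG*, 2025. arXiv:2504.07366.
19. H. Kaplan, W. Mulzer, L. Roditty, P. Seiferth, and M. Sharir. Dynamic planar Voronoi diagrams for general distance functions and their algorithmic applications. *Discrete Comput. Geom.* 64, 2020.
20. D. G. Kirkpatrick. Efficient computation of continuous skeletons. *FOCS*, 1979.
21. D. G. Kirkpatrick. Optimal search in planar subdivisions. *SIAM J. Comput.* 12, 1983.
22. C. H. Norton, S. A. Plotkin, and É. Tardos. Using separation algorithms in fixed dimension. *J. Algorithms* 13, 1992.
23. M. H. Overmars. *The Design of Dynamic Data Structures*. LNCS 156, Springer, 1983.
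24. M. H. Overmars and J. van Leeuwen. Maintenance of configurations in the plane. *J. Comput. Syst. Sci.* 23, 1981.
25. H. Wang. Dynamic 3D convex hulls revisited and applications. arXiv:2602.18653, 2026.
26. D. E. Willard. Log-logarithmic worst-case range queries are possible in space Θ(N). *Inf. Process. Lett.* 17, 1983.

| Symbol | Meaning |
|---|---|
| $H$, $n$, $N$ | Current planes, their number, and the capacity in updates |
| $b$, $L$ | Growth factor and number of levels |
| $P$, $E$ | Construction time per copy, and evictions per handler call |
| $\tau$, $M$ | Bounds on the copies per round and per block |
| $\beta$, $\Lambda$ | Last stamp of a block, and the planes with live copies stamped at most $\beta$ |
| $\Gamma_j$, $k_j$, $F_j$ | The $j$-th cutting, its depth, and the members that survive its pruning |
| $Y(p)$, $\sigma_p$ | Extent and spoke of $p$ |
| $C_1$, $C_2$ | Limits on prisms per member and on load |
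| $K_0$, $K$ | Bounds on the depth of the threshold in Lemma 9 |

Table 2: Notation.
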